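\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}[section]
\newtheorem{observation}{Observation}
\newtheorem{proposition}{Proposition}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Solve}{\textsf{Solve}}

\title{Computing paths and cycles of polynomial length\\ in undirected graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be the length of a longest path, or of a longest cycle, in an undirected graph. The best known polynomial-time guarantee, due to Gabow and Nie [ISAAC 2008], is length $\exp(\Omega(\sqrt{\log L}))$. Whether length $L^{\Omega(1)}$ can be reached has been open even for Hamiltonian graphs.

We give a deterministic polynomial-time algorithm that finds a path, or a cycle, of length at least $L^{\delta}$, where $\delta>0$ is an absolute constant. It also works with prescribed endpoints. In particular, undirected \textsc{Longest Path} has an $n^{1-\delta}$-approximation, which is impossible for directed graphs unless $\mathrm{P}=\mathrm{NP}$.

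The proof adapts a win/win argument on matroid rank that Fomin, Golovach, Korhonen, and Stamoulis designed for planar frameworks. Our matroid measures connectivity to a fixed path. Long cycles of large rank can be merged into one path, and long cycles of small rank can be cut off cheaply and saved for later. When no more long pieces can be found, we zoom in on a smaller scale.
\end{abstract}

\section{Introduction}\label{sec:intro}
The \emph{length} of a path or a cycle is its number of edges. We study polynomial-time approximation of the following problem.

\begin{center}
\fbox{\begin{minipage}{0.9\textwidth}
\textsc{Longest $(s,t)$-Path}\\[2pt]
\emph{Input:} An undirected graph $G$ and distinct vertices $s$ and $t$.\\
\emph{Task:} Find an $(s,t)$-path of maximum length.
\end{minipage}}
\end{center}

Several classical problems are special cases or close relatives of it.

\medskip\noindent\emph{Longest path and longest cycle.} For \textsc{Longest Path} one tries all pairs $s,t$. For \textsc{Longest Cycle} one tries all edges $st$ and looks for an $(s,t)$-path in $G-st$.

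\medskip\noindent\emph{Heaviest path.} Here the edges have nonnegative weights, and the total weight is maximized. A special case asks for a path through as many prescribed terminals as possible.

\paragraph{Approximation algorithms for \textsc{Longest Path}.}
Let $L$ denote the optimum and $n$ the number of vertices. Color-coding~\cite{AYZ} finds a path of length $\Omega(\log L)$ in polynomial time. Bj\"orklund and Husfeldt~\cite{BH} reached $\Omega((\log L/\log\log L)^2)$. Gabow~\cite{Gabow} obtained the first superpolylogarithmic bound, and Gabow and Nie~\cite{GN} improved it to $\exp(\Omega(\sqrt{\log L}))$. We know of no better bound for general graphs.

Polynomial length was known for restricted inputs. These include 3-connected graphs of bounded degree~\cite{FMS,CGYZ} and, by work of Feder and Motwani~\cite{FM}, all graphs of bounded degree or bounded genus. For Hamiltonian graphs, Feder and Motwani obtained length $n^{\Omega(1/\log\log n)}$.

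On the negative side, Karger, Motwani, and Ramkumar~\cite{KMR} ruled out ratio $2^{\Oh(\log^{1-\varepsilon}n)}$ unless NP has quasi-polynomial algorithms. For directed graphs, Bj\"orklund, Husfeldt, and Khanna~\cite{BHK} ruled out ratio $n^{1-\varepsilon}$ for every $\varepsilon>0$ unless $\mathrm{P}=\mathrm{NP}$. It remained open whether undirected graphs are as hard.

\paragraph{Our results.} We show that they are not, unless $\mathrm{P}=\mathrm{NP}$.

\begin{theorem}\label{thm:main}
There are a constant $\delta>0$ and a deterministic polynomial-time algorithm that, given an undirected graph whose longest $(s,t)$-path has length $L$, returns an $(s,t)$-path of length at least $L^\delta$. The same holds for longest paths with free ends and for longest cycles.
\end{theorem}

The induction needs a weighted statement. Put $\alpha=1/\delta$. For integer edge weights $w\ge0$, the \emph{mass} of a subgraph $H$ is $\mu(H)=\sum_{e\in E(H)}w(e)^\alpha$.

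\begin{theorem}\label{thm:weighted}
There is a deterministic algorithm that, given an $n$-vertex graph with nonnegative integer edge weights, distinct vertices $s,t$ in the same component, and $\tau\ge1$, returns in time $(n\tau)^{\Oh(1)}$ an $(s,t)$-path of weight at least $\min\{\tau,W^\delta\}$. Here $W$ is the maximum mass of an $(s,t)$-path.
\end{theorem}

By rounding and H\"older's inequality, this gives an $\Oh(n^{1-\delta})$-approximation for the heaviest path. It also gives a path through $\Omega(\mathrm{opt}^\delta)$ terminals. Our $\delta$ is extremely small, and we have not tried to optimize it.

\paragraph{Our techniques.}
A \emph{framework} is a graph with a matroid on its vertices. Fomin, Golovach, Korhonen, and Stamoulis~\cite{FGKS} find paths of large rank in planar frameworks by the following win/win argument. If many disjoint regions have large rank, they choose an independent transversal of the regions and route one path through it. Otherwise they zoom into a region of small rank. They keep partial solutions few by means of representative sets.

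Our input has no matroid, so we introduce one: the rank of a set is the number of disjoint paths from it to a fixed path $A$. The regions are long cycles found by recursion. An independent transversal now provides disjoint connections between the regions, while small rank provides a small separator. This takes over the role of the wall in~\cite{FGKS}, and neither planarity nor irrelevant vertices are needed. Representative sets are used to limit the number of recursive calls.

Other ingredients also have precedents. Induction on a power of the length over 3-connected components follows Jackson and Wormald~\cite{JW} and the algorithms in~\cite{FMS,CGYZ}. Improving a solution by recursively computed ears is central to~\cite{BH,Gabow,GN}. Growing a subcubic frame goes back to Simonovits~\cite{Sim}, and was developed for paths in~\cite{BHJ}. The representative families are those of Monien~\cite{Monien}, and Section~\ref{sec:flat} uses the heavy-path decomposition of Sleator and Tarjan~\cite{ST}.

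\subsection{Overview of the proof of Theorem~\ref{thm:main}}
With weights available, we may assume that the graph is 3-connected. By a theorem of Locke~\cite{Locke}, it is then enough to find a heavy path with arbitrary ends.

Suppose that some path $A$ has $p$ disjoint ears of large mass. We do not know these ears, but recursion finds a substitute for one of them. If we could find $p^{\Omega(1)}$ disjoint substitutes, we could combine $p^{\Omega(1)}$ of them into one path. Since $\delta$ is small, this gain would pay for any polynomial loss in mass.

We add recursively computed ears to $A$ one at a time. If the process continues for long, we get many disjoint heavy ears of $A$ or many disjoint heavy cycles, and the rank dichotomy deals with the cycles. If it stops early, then the few paths built so far cut an unknown ear into very many parts. One of a few new paths therefore has far more ears than $A$, on a smaller scale. We replace $A$ by it and repeat.

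It remains to find the first path $A$. If no edge of the optimal path is too heavy, then a root-to-leaf path of a depth-first search tree works. Otherwise we keep the heavy edge and add a small amount of weight to it.

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} contains definitions and the results that we cite. Section~\ref{sec:routing} develops the rank argument. Section~\ref{sec:flat} treats optimal paths without a heavy edge. Section~\ref{sec:heavy} treats the remaining case and proves both theorems. Section~\ref{sec:conclusion} lists open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic definitions}
\paragraph{Graphs.} Graphs are finite, undirected, and simple unless stated otherwise. Disjoint means vertex-disjoint. We write $w(H)$ for the total weight of a subgraph $H$. Note that $w(H)\ge\mu(H)^\delta$, and that every positive mass is at least $1$.

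\paragraph{Ears.} An \emph{ear} of a subgraph $A$ is a path with at least one edge whose ends are in $V(A)$ and whose inner vertices are not. In particular, every edge of $A$ is an ear of $A$. An ear \emph{runs in} a set $U$ if all its inner vertices are in $U$. A path with both ends in $V(A)$ is cut by $V(A)$ into ears, which we call its \emph{pieces} with respect to $A$.

\paragraph{Constants.} An absolute constant $c$ is fixed in Subsection~\ref{subsec:zoom}, independently of $\alpha$. We set
\[p_j=2^{cj},\qquad \alpha=4000\,p_2^5,\qquad \delta=1/\alpha,\qquad \varepsilon_0=1/1000.\]

\subsection{Paths and cycles in 3-connected graphs}

\begin{proposition}[Locke~\cite{Locke}; see also~\cite{BL}]\label{prop:locke}
For every path $Q$ in a 3-connected graph, there are ten cycles that together cover every edge of $Q$ at least four times.
\end{proposition}

Locke's proof builds the cycles explicitly from three internally disjoint paths between the ends of $Q$, so they can be found in polynomial time. One of them has weight at least $2w(Q)/5$. Joining $s$ and $t$ to it by two disjoint paths and taking the heavier arc gives the following.

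\begin{observation}\label{obs:close}
Given a path $Q$ and distinct vertices $s,t$ in a weighted 3-connected graph, we can find an $(s,t)$-path of weight at least $w(Q)/5$ in polynomial time.
\end{observation}

\begin{proposition}[Lov\'asz~\cite{Lovasz}]\label{prop:three}
Three edges of a 3-connected graph lie on a common cycle unless they have a common end or form an edge cut.
\end{proposition}

The cited result concerns disjoint edges. If exactly two of the edges meet at a vertex $v$, the statement follows from the 2-connectivity of $G-v$. The cycle can be found in polynomial time, for instance by~\cite{RS}.

\subsection{Frameworks}
Let $A$ be a path in $G$. For $Y\subseteq V(G)$, let $r(Y)$ be the maximum number of disjoint paths from $Y$ to $V(A)$, where a path may be a single vertex. This is the rank function of a matroid on $V(G)$, called a \emph{gammoid}~\cite{Oxley}. The \emph{rank} of a subgraph is the rank of its vertex set. By Menger's theorem, $r(Y)$ is the minimum size of a set that meets all paths from $Y$ to $V(A)$. Ranks, paths, and separators are computed by maximum flow. Greedy augmentation in the matroid gives the next observation.

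\begin{observation}\label{obs:transversal}
If $Y_1,\dots,Y_q$ are disjoint sets of rank at least $q\ell$, then we can find $q\ell$ disjoint paths to $V(A)$, exactly $\ell$ of which start in each $Y_i$.
\end{observation}

\section{Routing through many ears}\label{sec:routing}
We write $\Solve$ for the algorithm of Theorem~\ref{thm:weighted}. We call $\tau$ the \emph{cap} of a call, and allow any positive cap. The \emph{size} of a call is its number of vertices other than $s$ and $t$.

Until Subsection~\ref{subsec:proof}, we fix a weighted 3-connected graph $G$, an edge $e_0=st$ of weight $0$, and a cap $\tau>1$ that exceeds all edge weights. We assume that $\Solve$ is correct for caps at most $\max\{1,\tau/2\}$, and use only such caps. The aim of this section is Lemma~\ref{lem:rich}, which turns a path with many ears of large mass into a heavy path.

\subsection{Finding one ear}

\begin{lemma}\label{lem:query}
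Let $U,S\subseteq V(G)$ be disjoint and let $T>0$. Consider the paths that have distinct ends in $S$, have at least one inner vertex, and have all inner vertices in $U$. If one of them has mass at least $X^\alpha$, where $0<X\le T$, then we can find one of weight at least $X/2$. This takes polynomial time and calls of cap $T$ whose sizes sum to at most $|U|$. The same holds when one end is prescribed.
\end{lemma}

\begin{proof}
Consider each component $K$ of $G[U]$ with at least two neighbors in $S$. Add vertices $s',t'$ to $K$. Join both to every $v\in K$ that has a neighbor in $S$, using the largest weight of an edge from $v$ to $S$. Call $\Solve$ on this graph. For some $K$, the result has weight at least $X$.

In $G$, the result is either a path as required or a closed walk $C$ through one vertex $z\in S$. In the second case, $C$ is a cycle or a doubled edge. Take a path through $K$ from another neighbor $z'\in S$ to $C-z$, and continue to $z$ along the heavier arc of $C$.

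If an end $x$ is prescribed, join $s'$ according to $\{x\}$ and $t'$ according to $S\setminus\{x\}$.
\end{proof}

We call one use of Lemma~\ref{lem:query} a \emph{query} of cap $T$ on $U$. It \emph{fails} if it returns no path of weight at least $T/2$. In that case, none of the paths considered has mass at least $T^\alpha$.

\subsection{Combining ears and cycles}
The first lemma is a standard application of the Erd\H{o}s--Szekeres theorem.

\begin{lemma}\label{lem:ears}
Given $q^3$ disjoint ears of a path $A$, we can find a path that contains $q$ of them.
\end{lemma}

\begin{proof}
Each ear spans an interval of $A$. If $q$ of the intervals are disjoint, replace them by their ears. Otherwise $q^2$ intervals share a vertex. Among these, there are $q$ ears with left ends $a_1<\dots<a_q$ whose right ends $b_1,\dots,b_q$ form a monotone sequence. All left ends precede all right ends. Traverse the first ear from $a_1$ to $b_1$, walk along $A$ to $b_2$, traverse the second ear to $a_2$, walk to $a_3$, and so on.
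\end{proof}

Next we show that cycles of large rank can be merged. Put $m(q)=51q^6$.

\begin{lemma}\label{lem:merge}
Let $A$ be a path, and let $C_1,\dots,C_q$ be disjoint cycles that avoid $A$, each of rank at least $m(q)$. Then we can find a path of weight at least $\frac34\sum_i w(C_i)$.
\end{lemma}

\begin{proof}
Call $A,C_1,\dots,C_q$ the \emph{members}. By Observation~\ref{obs:transversal}, there are disjoint paths to $A$, with $51q^5$ of them starting on each cycle. Cut these paths at all vertices of members. Call a resulting subpath a \emph{segment} if its ends lie on different members. Segments are internally disjoint from each other and from the members, and each vertex is an end of at most two segments.

Every nonempty set of cycles is left by at least $51q^5$ segments. These join at most $q^2$ pairs of members, so one pair is joined by at least $51q^3$ segments. Hence the pairs joined by at least $51q^3$ segments form a connected graph on the members. Take a spanning tree of this graph. For each of its $q$ edges, greedily choose a \emph{bundle} of $17q^2$ segments so that all chosen segments are disjoint. This is possible because each choice excludes at most three segments.

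We now process the members one by one, viewing each as a path by ignoring one edge of a cycle. Scan the member until some bundle that is not yet served has had a $1/q$ fraction of its current ends scanned since the last cut. Cut there, assign the interval just scanned to this bundle, and discard the bundle's other segments. A bundle loses less than a $1/q$ fraction of its ends to each interval assigned to another bundle, so every bundle at this member is served. Each bundle is thinned twice. In the end, it has $17$ segments and one interval on each of its two members, and all intervals are disjoint.

Split each interval into at most four parts such that two vertices in the same part span at most a quarter of the interval's weight. In each bundle, two segments end in the same part on both sides. Add these two segments and delete the two arcs between their ends, including the inner vertices of the arcs.

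If $A$ is temporarily closed to a cycle by a new edge, each of these operations merges two cycles into one. The operations follow the edges of a tree, so a single cycle remains. It retains at least three quarters of the weight of each $C_i$. Delete the new edge.
\end{proof}

We are now ready for the main step.

\begin{lemma}\label{lem:round}
Let $A$ be a path with at least one edge, let $U\subseteq V(G)\setminus\{s,t\}$, let $q\ge1$ be an integer, and let $T>0$. With $q^{\Oh(1)}$ queries of cap $T$ on subsets of $U$, and time polynomial in $|V(G)|+q$, we can find one of the following:
\begin{itemize}
\item a path of weight at least $qT/4$;
\item a vertex set $Z$ and a list $\mathcal L$ of paths, both of size $q^{\Oh(1)}$, such that every ear of $A$ that runs in $U$ and avoids $Z$ can be cut into subpaths of mass less than $T^\alpha$, each of which is an ear of some path in $\mathcal L$.
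\end{itemize}
\end{lemma}

\begin{proof}
Ranks are taken in $G$ with respect to $A$. Put $m=m(q)$ and $k=2mq^3$, and let $N$ be a sufficiently large constant multiple of $q^3$. Start with $Z=\emptyset$ and perform at most $k$ phases as follows.

\medskip\noindent\emph{Growing a frame.} Each phase starts afresh with $F=A$ and $B=\emptyset$. Look for an ear of $F$ that has weight at least $T/2$, runs in $U$, and avoids $Z\cup B$. We do this by one query and by inspecting all single edges. If an ear is found, add it to $F$ and add its ends to $B$. If the ear is an edge already in $F$, add a parallel copy. Stop when $N$ ears have been added or the search fails.

The multigraph $F$ has maximum degree at most three. Let $F^+$ be $F$ with a new edge joining the ends of $A$. It has an ear decomposition, so it is 2-connected.

Suppose that the search fails. The set $B$ and the ends of $A$ cut $F$ into at most $3N+1$ paths. Any two of them lie on a common cycle of $F^+$, so their vertices lie on a common path of $F$. Put one such path into $\mathcal L$ for each pair, allowing the two paths of a pair to be equal. Return $Z\cup B$ and $\mathcal L$. If an ear of $A$ runs in $U$ and avoids $Z\cup B$, then its pieces with respect to $F$ have mass less than $T^\alpha$. Each piece is an ear of a listed path, as required.

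\medskip\noindent\emph{A frame with $N$ ears.} Let $F'$ be the union of the added ears. A cycle of $F'$, or a path of $F'$ between two vertices of $A$, contains the whole of the last added ear from which it uses an edge. Hence it has weight at least $T/2$.

The vertices of $A$ in $F'$ are leaves of $F'$. Each component of $F'$ contains at least two of them, namely the ends of its first ear. In a subcubic tree with $x$ marked leaves, $\lfloor x/2\rfloor$ disjoint paths join marked leaves. So if $F'$ contains at least $3q^3$ vertices of $A$, we obtain $q^3$ disjoint ears of $A$ of weight at least $T/2$, and Lemma~\ref{lem:ears} finishes the proof.

Otherwise, the number of edges of $F-V(A)$ exceeds its number of vertices by at least $N-3q^3$. We find $q$ disjoint cycles in it by the usual greedy procedure~\cite{Sim}. Prune vertices of degree at most one, suppress vertices of degree two, and remove a shortest cycle. This cycle has $\Oh(\log N)$ vertices, so its removal lowers the excess of edges by $\Oh(\log N)$. If all $q$ cycles have rank at least $m$, then Lemma~\ref{lem:merge} finishes the proof.

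\medskip\noindent\emph{Saving a cycle of small rank.} Otherwise, let $C$ be one of the cycles with $r(C)<m$. Since $F^+$ is 2-connected, $F'$ contains two disjoint paths from $C$ to $A$. Follow each of them from $C$ until the traversed subpath has rank $2k$ or reaches $A$. Call these two subpaths the \emph{legs} of $C$.

Each leg has rank at most $2k$, so $C$ together with its legs has rank less than $m+4k$. Add to $Z$ a minimum set separating this union from $A$. Save $C$ and its legs, and end the phase.

Every vertex of an ear added in a later phase has a path to $A$ in $G-Z$. Thus cycles and legs saved in different phases are disjoint. At all times, $|Z|\le k(m+4k)$.

\medskip\noindent\emph{After $k$ phases.} We have saved cycles $C_1,\dots,C_k$ and $2k$ disjoint legs. We claim that the first vertices of the legs form an independent set of the gammoid. Indeed, a set of fewer than $2k$ vertices misses some leg. This leg reaches $A$ or has rank $2k$, so the set does not separate its first vertex from $A$.

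Hence there are $2k$ disjoint paths to $A$, two from each $C_i$. Fewer than $m$ of them meet any given $C_i$, because $r(C_i)<m$. Say that $i$ and $i'$ conflict if a path of one meets the cycle of the other. Every subgraph of the conflict graph has average degree at most $2(m-1)$. We can therefore choose $k/(2m)=q^3$ indices without conflicts.

For each chosen $i$, follow its two paths from $A$ until they first meet $C_i$, and join them by the heavier arc of $C_i$. This gives $q^3$ disjoint ears of $A$ of weight at least $T/4$. Apply Lemma~\ref{lem:ears}.
\end{proof}

\subsection{Zooming}\label{subsec:zoom}
Fix a number $\xi$ with $1/2<\xi\le\tau$, and set
\[\xi_j=\xi/2^j,\qquad q_j=40\cdot4^j,\qquad J=2\lceil\log_2\tau\rceil+4.\]
We choose $c$ so that, for every $j\ge1$, the number $p_j$ exceeds $100q_j^6$ and also exceeds the bounds of Lemma~\ref{lem:round} for $q=q_j$ on $|Z|$, on $|\mathcal L|$, and on the number of queries. None of these bounds depends on $\alpha$.

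A pair $(A,U)$ is \emph{$j$-rich} if the path $A$ has $p_j$ disjoint ears that run in $U$ and have mass at least $\xi_j^\alpha$. It is \emph{rich} if it is $j$-rich for some $j\in\{1,\dots,J\}$.

\begin{lemma}\label{lem:shatter}
Let $i\ge2$ be an integer. Let $\mathcal S$ be a family of edge-disjoint subpaths of a path, each of mass less than $\xi_i^\alpha$, with total mass at least $\xi_{i/2}^\alpha/p_i$. Then, for some $j$ with $i<j\le J/2$, there are $p_j^5$ disjoint members of $\mathcal S$ of mass at least $\xi_j^\alpha$.
\end{lemma}

\begin{proof}
For $j>i$, let $\mathcal S_j$ consist of the members with mass in $[\xi_j^\alpha,\xi_{j-1}^\alpha)$. If $\mathcal S_j$ is nonempty, then $\xi_{j-1}>1$, and so $j\le J/2$. If $|\mathcal S_j|<2p_j^5$ for every $j$, then the total mass is less than
\[\sum_{j>i}2p_j^5\,\xi_{j-1}^\alpha\le4\cdot2^{5c(i+1)-\alpha i}\xi^\alpha\le2^{-ci-\alpha i/2}\xi^\alpha=\xi_{i/2}^\alpha/p_i,\]
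where we use $\alpha\ge26c$. This is a contradiction. So some $\mathcal S_j$ has at least $2p_j^5$ members, and we take every second one along the path.
\end{proof}

\begin{lemma}\label{lem:rich}
There is a procedure that, given a rich pair $(A,U)$ with $s,t\notin U$, finds a path of weight at least $10\xi$. On every input, it makes at most $p_j^3$ queries of cap $\xi_{2j}$ for each $j\le J$, all on subsets of $U$. Its remaining work takes time $(|V(G)|\tau)^{\Oh(1)}$.
\end{lemma}

\begin{proof}
A \emph{round} on $(A,j)$ applies Lemma~\ref{lem:round} with $q=q_j$ and $T=\xi_{2j}$. Note that $qT/4=10\xi$. If the round returns a list $\mathcal L$, we run rounds on $(A',j')$ for all $A'\in\mathcal L$ and all $j'$ with $2j<j'\le J$. We begin with $(A,j)$ for every $j\le J$.

Suppose that $(A,U)$ is $j$-rich and that its round returns $Z$ and $\mathcal L$. One of the $p_j$ disjoint ears avoids $Z$. It is cut into subpaths of mass less than $\xi_{2j}^\alpha$. For some $A'\in\mathcal L$, the subpaths that are ears of $A'$ have total mass at least $\xi_j^\alpha/p_j$. By Lemma~\ref{lem:shatter} with $i=2j$, the pair $(A',U)$ is $j'$-rich for some $j'$ with $2j<j'\le J$. The index cannot increase forever, so some round finds the required path.

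At most $2^j$ sequences of indices end in $j$. In each of them, the earlier indices sum to less than $j$, so the sequence gives rise to at most $p_j$ rounds with index $j$. Each round makes at most $p_j$ queries. The total is at most $2^jp_j^2\le p_j^3$.
\end{proof}

\section{Optimal paths without a heavy edge}\label{sec:flat}
Let $P^*$ be an $(s,t)$-path of maximum mass $W$. We may assume that $W\ge1$. Put $\tau^*=\min\{\tau,W^\delta\}$. The algorithm will try all values $\xi=\tau/2^i>1/2$ with integer $i\ge0$, so in the analysis we assume that
\[\tau^*/2<\xi\le\tau^*.\]
By Observation~\ref{obs:close}, any path of weight $10\xi$ then yields an $(s,t)$-path of weight at least $\tau^*$. This section proves the following.

\begin{lemma}\label{lem:flat}
If every edge of $P^*$ has weight at most $(1-\varepsilon_0)\tau^*$, then the procedure of Subsection~\ref{subsec:procedure} finds a path of weight at least $10\xi$.
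\end{lemma}

We will see that some root-to-leaf path of a depth-first search tree is rich. Running Lemma~\ref{lem:rich} on the whole graph for each such path would multiply the running time by $|V(G)|$ at every level of recursion. We therefore make queries only in subtrees whose sizes decrease geometrically.

\subsection{Search trees and representative families}
Take a depth-first search tree rooted at $s$ whose first edge is $e_0$. Since $G-s$ is connected, $t$ is the only child of $s$. Let $D_x$ be the set of descendants of $x$, including $x$. It induces a connected subgraph, and all its neighbors are ancestors of $x$.

For each vertex that is not a leaf, call one child with the most descendants \emph{principal}. All other vertices, including the root, are \emph{secondary}. The \emph{line} of $x$ is the root-to-leaf path through $x$ that follows principal children from $x$ onwards. If $v$ is the lowest secondary ancestor of $x$, possibly $x$ itself, then $x$ and $v$ have the same line and $D_x\subseteq D_v$.

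For a secondary vertex $y\ne s$, a \emph{$y$-ear} is a path between two proper ancestors of $y$ that has at least one inner vertex and has all inner vertices in $D_y$.

\begin{lemma}\label{lem:rep}
Given $y$, $T$, and an integer $h\ge1$, we can compute a family of $y$-ears of weight at least $T/2$ with the following property. For every set $Y$ of at most $h$ vertices, if some $y$-ear of mass at least $T^\alpha$ has both ends outside $Y$, then so does some member of the family. This takes at most $(2h+1)(h+1)$ queries of cap $T$ on $D_y$.
\end{lemma}

\begin{proof}
Query repeatedly for a $y$-ear whose ends differ from all ends found so far. If $h+1$ ears are found, one of them has both ends outside $Y$. Otherwise a query fails, and every $y$-ear of mass at least $T^\alpha$ has an end in the set $X$ of at most $2h$ ends found.

For each $x\in X$, query repeatedly for $y$-ears from $x$ with distinct second ends, until $h+1$ are found or a query fails. Suppose that a $y$-ear of mass at least $T^\alpha$ has ends $x\in X$ and $x'$, both outside $Y$. If $h+1$ ears were found for $x$, one has its second end outside $Y$. Otherwise $x'$ is one of the second ends found.
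\end{proof}

The next lemma uses these families to find an ear in a principal subtree without any further query.

\begin{lemma}\label{lem:principal}
Let $R$ be a root-to-leaf path, and let $x\notin V(R)$ be the principal child of a vertex $z\in V(R)$. Let $Y\subseteq V(R)\setminus\{z\}$ with $|Y|\le h$. Suppose that $R$ has an ear $\sigma$ with inner vertices in $D_x$ and ends outside $Y$, and that some piece $\sigma'$ of $\sigma$ with respect to the line of $x$ has mass at least $T^\alpha$. Given the families of Lemma~\ref{lem:rep}, we can find in polynomial time an ear of $R$ that runs in $D_x$, has ends outside $Y$, and has weight at least $T/4$.
\end{lemma}

\begin{proof}
If $\sigma'$ is a single edge, it has weight at least $T$. We try every edge and use Menger's theorem to look for a suitable ear through it.

Otherwise $\sigma'$ is a $y$-ear, where $y$ is a secondary child of a vertex of the line in $D_x$. Its ends are outside $Y$. So the family of $y$ contains an ear $Q$ whose ends $u,v$ are outside $Y$, with $u$ above $v$. We try all $y$ and $Q$. If $v\in V(R)$, then $Q$ is as required. If $v\in D_x$ and $u\in V(R)\setminus\{z\}$, extend $Q$ from $v$ up the line to $z$.

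In the remaining case, $Q$ and the part of the line between $u$ and $v$ form a cycle $C$ in $D_x\cup\{z\}$. Put $S=V(R)\setminus Y$. We claim that $G[D_x\cup S]$ has two disjoint paths from $C$ to $S$. Otherwise one vertex $b$ meets all such paths. The part of the line from $u$ up to $z$ is one of them, so $b\notin D_y$. But $D_y$ is connected and contains inner vertices of both $Q$ and $\sigma'$. From an inner vertex of $\sigma'$, one of the two directions along $\sigma$ reaches $S$ without meeting $b$. This is a contradiction.

If $z$ lies on $C$, we may take the single vertex $z$ as one of the two paths. Joining the paths by the heavier arc of $C$ gives the required ear.
\end{proof}

\subsection{The procedure and the proof of Lemma~\ref{lem:flat}}\label{subsec:procedure}
The procedure has three steps.
\begin{enumerate}
\item For every secondary vertex $v$, run Lemma~\ref{lem:rich} on the line of $v$ and the set $D_v\setminus\{s,t\}$.
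\item For every secondary $y\ne s$ and every $j\le J/2$, compute the family of Lemma~\ref{lem:rep} with $T=\xi_{2j}$ and $h=2q_j^3$. By the choice of $c$, this takes at most $p_j$ queries.
\item For every root-to-leaf path $R$ and every $j\le J/2$, greedily collect disjoint ears of $R$ of weight at least $\xi_{2j}/4$, as described next. If $q_j^3$ are found, Lemma~\ref{lem:ears} gives a path of weight at least $10\xi$.
\end{enumerate}
A \emph{side subtree} of $R$ is a set $D_x$ such that $x\notin V(R)$ and the parent of $x$ is on $R$. These are the components of $G-V(R)$. In Step~3, let $Y$ be the set of ends of the ears collected so far. The next ear must have ends outside $Y$. It is either a single edge, or it runs in a side subtree $D_x$ that has not been used yet. We look for it in the stored family if $x$ is secondary, and by Lemma~\ref{lem:principal} if $x$ is principal. Step~3 makes no queries.

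\begin{proof}[Proof of Lemma~\ref{lem:flat}]
We first locate many pieces of $P^*$.

\begin{claim}\label{cl:dfs}
There are a root-to-leaf path $R$ and an index $2\le j\le J/2$ such that $P^*$ has $p_j^5$ disjoint pieces with respect to $R$, each of mass at least $\xi_j^\alpha$.
\end{claim}

\begin{proof}
Let $f(x)$ be the total mass of the edges of $P^*$ whose lower end is in $D_x$. Let $R=v_0v_1\cdots v_\ell$ start at the root and always move to a child that maximizes $f$. It contains $s$ and $t$. Put $f_i=f(v_i)$ and $f_{\ell+1}=0$.

Assign a piece of $P^*$ to $v_i$ if it is a single edge with lower end $v_i$, or if its inner vertices lie in a side subtree at $v_i$. The pieces assigned to $v_i$ have total mass $f_i-f_{i+1}$. Each has mass at most $\max\{f_{i+1},\beta\}$, where $\beta=((1-\varepsilon_0)\tau^*)^\alpha$.

Call a piece \emph{large} if its mass is at least $\xi_2^\alpha$, and put $\pi=2p_2^5$. If there are $\pi$ large pieces, take every second one and set $j=2$. Otherwise, let $b_i$ be the number of large pieces at $v_i$, and let $s_i$ be the total mass of the other pieces at $v_i$. Then
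\[f_i\le(1+b_i)\max\{f_{i+1},\beta\}+s_i .\]
Backward induction gives $W=f_0\le2^{\pi}(\beta+\sum_is_i)$. By the choice of $\alpha$, we have $\beta\le(\tau^*)^\alpha/2^{\pi+1}$. Hence
\[\sum_is_i\ge(\tau^*)^\alpha/2^{\pi+1}\ge\xi_1^\alpha .\]
Apply Lemma~\ref{lem:shatter} with $i=2$ to the pieces that are not large.
\end{proof}

Fix $R$, $j$, and the $p_j^5$ ears of the claim. Assume that no pair examined in Step~1 is rich, since otherwise we are done.

Let $\sigma$ be one of the ears, with inner vertices in a side subtree $D_x$. Some piece of $\sigma$ with respect to the line of $x$ has mass at least $\xi_{2j}^\alpha$. If not, Lemma~\ref{lem:shatter} with $i=2j$ would show that the pair of the lowest secondary ancestor of $x$ is rich. It follows that fewer than $p_{2j}=p_j^2$ of the ears have inner vertices in $D_x$, since otherwise that pair would be $2j$-rich.

We can thus select $p_j^3$ of the ears so that each is a single edge or has its own side subtree. Consider Step~3 for $R$ and $j$ at a moment when fewer than $q_j^3$ ears have been collected. Then $|Y|\le2q_j^3$. Discard a selected ear if it has an end in $Y$, if its side subtree has been used, or if its side subtree is rooted at the principal child of a vertex of $Y$. At most $5q_j^3<p_j^3$ ears are discarded.

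Take a remaining ear. If it is a single edge, it can itself be collected. Otherwise Lemma~\ref{lem:rep} or Lemma~\ref{lem:principal} provides a new ear. So Step~3 collects $q_j^3$ ears.
\end{proof}

\section{Optimal paths with a heavy edge}\label{sec:heavy}
We keep the notation of Section~\ref{sec:flat}. Every edge other than $e_0$ lies on an $(s,t)$-path, so an edge of weight at least $\tau^*$ solves the problem. It remains to treat the case in which $P^*$ has an edge $e_1$ with
\[w(e_1)=\tau^*-\Delta,\qquad \Delta=\varepsilon\tau^*,\qquad 0<\varepsilon<\varepsilon_0 .\]
The other edges of $P^*$ have total mass
\begin{equation}\label{eq:lambda}
\lambda\ge\bigl(1-(1-\varepsilon)^\alpha\bigr)(\tau^*)^\alpha\ge\varepsilon(\tau^*)^\alpha,
\qquad\text{and hence}\qquad(\lambda/2)^\delta\ge2\Delta .
\end{equation}
We cannot afford to lose a constant factor on $e_1$. We can afford it on the rest of the path.

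\subsection{A heavy edge at a terminal}

\begin{lemma}\label{lem:terminal}
If $e_1$ is incident with $s$ or $t$, we can find an $(s,t)$-path of weight at least $\tau^*$ without knowing $e_1$. This takes $\Oh(\tau)$ calls of cap $1$, and $\Oh(\tau/d)$ calls of cap $3d$ for each power of two $d$ with $1\le d\le\varepsilon_0\tau$.
\end{lemma}

\begin{proof}
By symmetry, let $e_1$ be incident with $s$. For a threshold $\theta$, obtain $G_\theta$ by deleting $e_0$ and the edges at $s$ of weight less than $\theta$, and giving weight $0$ to the other edges at $s$. An $(s,t)$-path of weight $X$ in $G_\theta$ has weight at least $\theta+X$ in $G$. If $\theta\le w(e_1)$, then $P^*$ has mass $\lambda$ in $G_\theta$.

Call $\Solve$ on $G_\theta$ with cap $1$ for every integer $0\le\theta\le\tau$. If $\Delta<1$, the call with $\theta=w(e_1)$ succeeds.

For every $d$ as in the statement, also call $\Solve$ with cap $3d$ for every multiple $\theta$ of $d$ in $[0,\tau]$. If $\Delta\ge1$, take $d\le\Delta<2d$ and $w(e_1)-d<\theta\le w(e_1)$. By~\eqref{eq:lambda}, the call returns weight at least $\min\{3d,2\Delta\}\ge d+\Delta$. This suffices.
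\end{proof}

\subsection{A heavy edge away from the terminals}

\begin{lemma}\label{lem:away}
If $e_1$ is disjoint from $e_0$ and is given, we can find an $(s,t)$-path of weight at least $\tau^*$. This takes at most three calls or queries of cap $6\varepsilon_0\tau$ and one run of Lemma~\ref{lem:rich}.
\end{lemma}

\begin{proof}
Suppose first that $G-e_0-e_1$ has a cut vertex $z$. Since $G-z$ is 2-connected, deleting $e_0$ and $e_1$ splits it into exactly two components $K_1,K_2$, and both edges join $K_1$ to $K_2$. The cycle $P^*+e_0$ passes between $K_1$ and $K_2$ an even number of times, so it does not do so through $z$. Hence $P^*-e_1$ consists of a path in $K_1+z$ and a path in $K_2+z$. One of them has mass at least $\lambda/2$. For each $i$, call $\Solve$ in $G[K_i\cup\{z\}]$ between the ends of $e_0$ and $e_1$. Complete the result by $e_1$ and any path in the other component. By~\eqref{eq:lambda}, one of the two results is heavy enough.

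From now on, $G-e_0-e_1$ has no cut vertex. Take an $(s,t)$-path $R$ through $e_1$, and call the components $R_1,R_2$ of $R-e_1$ the \emph{strands}. Each has at least two vertices. We consider only ears of $R$ other than $e_0$ and $e_1$. An ear is a \emph{rung} if its ends lie on different strands, and a \emph{detour} otherwise. A detour of weight at least $\Delta$ solves the problem, as we can substitute it into its strand.

Run Lemma~\ref{lem:rich} on $(R,V(G)\setminus\{s,t\})$. Suppose that all pieces of $P^*$ other than $e_1$ have mass less than $3(6\Delta)^\alpha\le(14\varepsilon\xi)^\alpha$. Put $i=\lfloor\log_2(1/(14\varepsilon))\rfloor\ge2$. Each of these pieces has mass less than $\xi_i^\alpha$, and their total mass is
\[\lambda\ge\varepsilon\xi^\alpha\ge(28\varepsilon)^{\alpha/2}\xi^\alpha\ge\xi_{i/2}^\alpha .\]
By Lemma~\ref{lem:shatter}, the pair is rich, and we are done. So assume that some piece $\sigma\ne e_1$ of $P^*$ has mass at least $3(6\Delta)^\alpha$.

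We make three queries on $V(G)\setminus V(R)$, with ends in $V(R_1)$, in $V(R_2)$, and in $V(R)$, respectively. We also inspect all single edges. Since $6\Delta\le6\varepsilon_0\tau$, we obtain an ear of weight at least $3\Delta$. If some detour has mass at least $(6\Delta)^\alpha$, we obtain a detour of weight at least $3\Delta$.

\medskip\noindent\emph{The structure around a rung.} Let $\nu$ be $w$ or $\mu$. Let $Q$ be a rung from $u\in V(R_1)$ to $v\in V(R_2)$ with $\nu(Q)>0$ and with inner vertices in a component $K$ of $G-V(R)$. Let $N_i$ be the set of neighbors of $K$ on $R_i$.

A vertex of $Q$ is \emph{early} if the subpath from $u$ to it has less than a third of $\nu(Q)$. It is \emph{late} if the subpath from it to $v$ has less than a third. No vertex is both, and a subpath from an early to a late vertex has more than a third of $\nu(Q)$.

A vertex of $N_1\cup N_2$ is \emph{joined} to an inner vertex of $Q$ if some path between them has all inner vertices in $K-V(Q)$. As $K$ is connected, every vertex of $(N_1\cup N_2)\setminus\{u,v\}$ is joined to some inner vertex of $Q$. If a vertex of $N_1\setminus\{u\}$ is joined to a vertex that is not early, we get a detour from $u$ with at least a third of $\nu(Q)$. The same holds symmetrically for $N_2$. So either we find such a detour, or:
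\begin{quote}
$(\ast)$ vertices of $N_1\setminus\{u\}$ are joined only to early vertices, and vertices of $N_2\setminus\{v\}$ are joined only to late vertices.
\end{quote}
A \emph{bridge} is a rung that is a single edge, or a component of $G-V(R)$ with neighbors on both strands. There is at least one bridge, since $G-e_0-e_1$ is connected.

\medskip\noindent\emph{Case 1: there are at least two bridges.} Let $Q$ be the ear of weight at least $3\Delta$ that we found. We may assume that it is a rung. If $Q$ is a single edge, then $e_0,e_1,Q$ do not form a cut, because another bridge connects the strands. Proposition~\ref{prop:three} gives the required path.

Otherwise, we may assume $(\ast)$ for $Q$ and $\nu=w$. Contract $K$ to a vertex $\kappa$. The resulting simple graph is 3-connected. Indeed, a separator of size at most two that avoids $\kappa$ would separate $G$. Deleting $\kappa$ and one more vertex leaves a connected part of the cycle $R+e_0$, to which all other vertices remain attached.

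If $N_1=\{u\}$, let $f=u\kappa$. If $N_2=\{v\}$, let $f=\kappa v$. Otherwise, split $\kappa$ into adjacent vertices $\kappa_1,\kappa_2$, where $\kappa_i$ is adjacent to $N_i$, and let $f=\kappa_1\kappa_2$. Both new vertices have degree at least three, so the split preserves 3-connectivity~\cite{Tutte}.

Again $e_0,e_1,f$ do not form a cut, so they lie on a cycle. This cycle passes through $K$ exactly once, from some $u'\in N_1$ to some $v'\in N_2$. Either $u'=u$ or $u'$ is joined to an early vertex. Either $v'=v$ or $v'$ is joined to a late vertex. The two joining paths are disjoint by $(\ast)$. Hence there is a path from $u'$ to $v'$ through $K$ of weight more than $w(Q)/3\ge\Delta$. Substitute it into the cycle and delete $e_0$.

\medskip\noindent\emph{Case 2: there is exactly one bridge.} Since $G-e_0-e_1$ has no cut vertex, this bridge is a component $K$ with $|N_1|,|N_2|\ge2$. It suffices to show that some detour has mass at least $\mu(\sigma)/3$. We may therefore assume that $\sigma$ is a rung from $u$ to $v$, and that $(\ast)$ holds for $Q=\sigma$ and $\nu=\mu$.

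The cycle $P^*+e_0$ changes strands an even number of times, so $P^*$ has another piece that is a rung. Let its ends be $u'\in N_1$ and $v'\in N_2$. Its inner vertices lie in a component $K'$ of $K-V(\sigma)$, and $K'$ is adjacent to an inner vertex $x$ of $\sigma$.

If $u'\ne u$, then $x$ is early. If $v'\ne v$, then $x$ is late. So at most one of these inequalities holds. At least one holds because $P^*$ is a path. By symmetry, let $u'=u$ and let $x$ be late.

Take any $z\in N_1\setminus\{u\}$. It is joined to an early vertex $x'$, and by $(\ast)$ the joining path avoids $K'$. Go from $z$ to $x'$, then along $\sigma$ to $x$, and then through $K'$ to $u$. This is a detour of mass more than $\mu(\sigma)/3$.
\end{proof}

There are only a few candidates for $e_1$. Let $f_1,f_2,f_3$ be the three heaviest edges disjoint from $e_0$. If there are fewer than three such edges, we simply try them all.

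\begin{observation}\label{obs:candidates}
If $e_1$ is disjoint from $e_0$ and $e_1\notin\{f_1,f_2\}$, then some $(s,t)$-path contains two of $f_1,f_2,f_3$, and every such path has weight at least $\tau^*$.
\end{observation}

\begin{proof}
All three edges have weight at least $w(e_1)>\tau^*/2$. If no two of them lie on a cycle with $e_0$, then $\{e_0,f_1,f_2\}$ and $\{e_0,f_1,f_3\}$ are cuts by Proposition~\ref{prop:three}. Their symmetric difference is a cut of size two, which is impossible.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:weighted} and~\ref{thm:main}}\label{subsec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Add a new edge $e_0=st$ of weight $0$, and keep only the block containing it. Every other edge now lies on an $(s,t)$-path. If an edge has weight at least $\tau$, return a path through it. For $\tau\le1$ this settles the call, since otherwise $W=0$. So let $\tau>1$, and assume correctness for caps at most $\max\{1,\tau/2\}$.

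Compute the tree of 3-connected components~\cite{Tutte,HT}, and root it at the component containing $e_0$. Each component $H$ is a cycle, a set of parallel edges, or a simple 3-connected graph. It has a \emph{reference edge}, which is $e_0$ or the virtual edge shared with its parent. Each other virtual edge of $H$ stands for the two-terminal subgraph described by a child.

Process the tree bottom-up. For each $H$, we compute a path between the ends of its reference edge, in the subgraph described by $H$. Its weight will be at least $\min\{\tau,W_H^\delta\}$, where $W_H$ is the maximum mass of such a path. We assign this weight to the corresponding virtual edge of the parent. If it reaches $\tau$, we finish at once. Otherwise the mass of that virtual edge is at least $W_H$. Thus replacing subgraphs by virtual edges never decreases the maximum mass, and every path that we find expands to a real path of the same weight.

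If $H$ is a cycle, take its only path. If it is a set of parallel edges, take the heaviest one. If it is 3-connected, treat its reference edge as $e_0$ and return the heaviest of the following candidates:
\begin{itemize}
\item a path through a heaviest edge, and paths through two of $f_1,f_2,f_3$;
\item the paths produced by Lemma~\ref{lem:terminal};
\item for every $\xi=\tau/2^i>1/2$, the paths produced by Lemma~\ref{lem:flat}, and by Lemma~\ref{lem:away} with $e_1=f_1$ and with $e_1=f_2$, converted by Observation~\ref{obs:close} where necessary.
\end{itemize}
The calls and queries of cap $6\varepsilon_0\tau$ do not depend on $\xi$, so we make them only once. By the three lemmas and Observation~\ref{obs:candidates}, some candidate has weight at least $\tau^*$. This proves correctness.

\medskip\noindent\emph{Running time.} We show that a call of size $n\ge1$ and cap $\tau\ge1$ takes time at most $\gamma n^a\tau^b$, for constants $a\ge2$, $b$, and $\gamma$. Consider all the work outside recursive calls of cap greater than $1$. Since $p_J=\Oh(\tau^{2c})$, this work is at most $\gamma_0n^a\tau^b$ for some $\gamma_0$, once $a$ and $b$ are large enough. By induction and convexity, a query of cap $T>1$ on $U$ costs at most $\gamma|U|^aT^b$.

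Consider a 3-connected component with $n'$ vertices besides the ends of its reference edge. Every call made for it has size at most $n'$. In its search tree, the sets $D_v\setminus\{s,t\}$ of the secondary vertices $v$ with exactly $i$ secondary proper ancestors are disjoint and have size at most $n'/2^i$. Therefore
\[\sum_{v\text{ secondary}}|D_v\setminus\{s,t\}|^a\le2(n')^a .\]
So the recursive calls for this component cost at most $\gamma(n')^a$ times
\[\sum_{i\ge0}\sum_{j\ge1}\Oh(p_j^3)\Bigl(\frac{\tau}{2^{i}4^{j}}\Bigr)^b+\sum_{d\le\varepsilon_0\tau}\Oh(\tau/d)(3d)^b+\Oh(1)\,(6\varepsilon_0\tau)^b,\]
where $d$ ranges over powers of two. The hidden constants do not depend on $b$. For large enough $b$, this expression is at most $\tau^b/2$.

The numbers $n'$ of all components sum to at most $n$. Hence the total time is at most $(\gamma_0+\gamma/2)n^a\tau^b$, and we take $\gamma=2\gamma_0$.
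\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Give every edge weight $1$ and set $\tau=|V(G)|$. Then mass equals length, and Theorem~\ref{thm:weighted} returns an $(s,t)$-path of length at least $L^\delta$. For paths with free ends, try all pairs $s,t$. For cycles, run the algorithm on $G-st$ for every edge $st$ that lies on a cycle, and add $st$. The best result has length at least $(L-1)^\delta+1\ge L^\delta$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}
We have shown that paths and cycles of length $L^{\Omega(1)}$ can be found in polynomial time in every undirected graph. We close with three questions.

The first concerns the exponent. The main reason that $\delta$ is so small is Claim~\ref{cl:dfs}, where the mass lost is exponential in the number of ears required. Can one obtain a reasonable exponent, or even length $L^{1-\varepsilon}$ for every fixed $\varepsilon>0$? The lower bound of~\cite{KMR} does not exclude this.

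Second, Theorem~\ref{thm:weighted} uses a matroid only as a tool, and its objective is additive. Given a framework, can one find in polynomial time a path whose rank is a fixed power of the optimum? This would be an approximation counterpart of the exact algorithm in~\cite{FGKS}. We do not know the answer even for partition matroids.

Finally, our recursion gives a polynomial running time of very large degree. It would be interesting to reach length $L^{\Omega(1)}$ in nearly linear time.

\end{document}
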